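\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\n}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

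\title[The conductor zeta function for $GL(n)$]{The rationality of the conductor zeta function for $GL(n)$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a global function field. We consider the conductor zeta function $Z_n(u)$, which counts all cuspidal automorphic representations of $GL_n$ over $k$ by the degree of their conductor. We prove that $Z_n(u)$ is a rational function for every $n$ and that it is determined by the zeta function of $k$. In particular, we obtain the Weyl-Schanuel law for the universal family over $k$ with a power saving. The main step is to show that the contribution of Eisenstein series to the trace formula at newform level involves the conductors of the inducing representations, but no conductors of pairs.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be the function field of a smooth, projective, geometrically connected curve $X$ of genus $g$ over $\mathbb{F}_q$. Let $\mathbb{A}$ be its ring of ad\`eles, $h$ its class number, and $\zeta(u)=\sum_{\n}u^{\deg\n}$ its zeta function, where $\n$ runs over effective divisors. We fix an id\`ele $\mathbf{a}$ of degree one. A cuspidal automorphic representation $\pi$ of $GL_n(\mathbb{A})$ has a conductor $\n(\pi)$. The {\it conductor zeta function} is
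\[
 Z_n(u)=\sum_{\pi}u^{\deg\n(\pi)}=\sum_{D\geq0}N_n(D)u^D,
\]
where $\pi$ runs over all cuspidal representations whose central character is trivial on $\mathbf{a}$. No condition is imposed on the ramification or on the characteristic. In this paper we establish the following for every $n\geq1$:
\[
\begin{aligned}
&\bullet\ \text{(Rationality, Theorem \ref{main})} && Z_n(u)\in\mathbb{Q}(u);\\
&\bullet\ \text{(Dependence on the curve, Theorem \ref{main})} && Z_n(u)\ \text{depends only on $n$ and $\zeta(u)$};\\
&\bullet\ \text{(Weyl-Schanuel law, Corollary \ref{weyl})} && N_n(D)=C_nq^{(n+1)D}+O(D^{A}q^{nD}).
\end{aligned}
\]
Here $C_n>0$ is explicit and $A$ is a constant.

The set of all cusp forms on $GL_n$, ordered by conductor, is the universal family of Sarnak \cite{SST}. Over number fields, Brumley and Mili\'cevi\'c \cite{BM} conjectured an asymptotic formula for its size, modelled on Schanuel's count of points of bounded height on $\mathbb{P}^n$. They proved it for $n\leq2$, and for larger $n$ they treated the forms which are spherical at infinity. Brumley, Lesesvre, and Mili\'cevi\'c \cite{BLM} obtained power savings for Hecke characters and for $GL_2$ over $\mathbb{Q}$ by studying the analytic continuation of the conductor zeta function. This leaves the question of how far the function continues. Over a function field the height zeta function of $\mathbb{P}^n$ is rational \cite{Wan}. On the other hand, the series which counts cyclic cubic extensions of a rational function field of characteristic three by conductor has a natural boundary \cite[Theorem 5.1]{Gundlach}. Our result shows that the analogy with $\mathbb{P}^n$ is the correct one in every rank.

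Exact counts of cusp forms over function fields go back to Harder, Li, and Weisinger \cite{HLW} and to Drinfeld \cite{Drinfeld} for $GL_2$. In higher rank, Deligne and Flicker \cite{DF} treated forms with at least two Steinberg places and no other ramification, and Yu \cite{Yu} treated everywhere unramified forms. These works, like the conjectures of Deligne \cite{Deligne}, fix the ramification. In $Z_n(u)$ the constant field is fixed, and we sum over all ramification, however wild.

We apply the trace formula of L. Lafforgue \cite{Laf97,Laf02} to the level subgroups of newform theory. Yu \cite{Yu} evaluated its continuous part at level one by the argument principle. At higher level the intertwining operators are matrices of unbounded size, and their normalizing factors contain the Rankin-Selberg conductors of pairs of inducing representations. If those conductors survived, no recursion among the series $Z_m(u)$ would be possible.

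Two local results remove this obstacle. We first construct a basis of oldforms in an induced representation which, after rescaling by monomials, remains a basis on the whole closed positive chamber, including its boundary at infinity (Theorem \ref{frame}). This builds on Reeder's description of oldforms \cite{Reeder}. The proof uses Bernstein-Zelevinsky derivatives, together with deformation to general position in the manner of Cogdell and Piatetski-Shapiro \cite{CPS}. We then compute the order at infinity of the Jacquet integral of a newvector (Proposition \ref{order}). It follows that, for cuspidal representations $\pi_i$ of $GL_{n_i}(\mathbb{A})$, the global intertwining operator acts on the newvector by a function with winding number
\begin{equation}
\label{intro-winding}
 n_1\deg\n(\pi_2)+n_2\deg\n(\pi_1)+\text{constant}.
\end{equation}
For $GL_2$ over $\mathbb{Q}$, the corresponding scattering determinants were computed by Huxley \cite{Huxley}.

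The geometric side counts vector bundles with a surjection onto the structure sheaf of a divisor. We sum over the divisor by refining the count of nilpotent endomorphisms due to Schiffmann \cite{Schiffmann} and Mozgovoy and Schiffmann \cite{MS}. At level one, the link between such counts and truncated traces appears in \cite{Chaudouard,Yu}. Our argument gives a recursion in $n$. We do not evaluate its combinatorial coefficients, so we do not give a closed formula for $Z_n(u)$.

The paper is arranged as follows. Section \ref{sec:local} contains the local theory. In Section \ref{sec:spectral} we prove \eqref{intro-winding} and evaluate the spectral side. Sections \ref{sec:clusters} and \ref{sec:nilpotent} deal with the geometric side, and the two sides are compared in Section \ref{sec:main}.

\section{Oldforms in Induced Representations}
\label{sec:local}

\subsection{Level raising operators}

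Let $F$ be a non-archimedean local field with ring of integers $\cO$, uniformizer $\varpi$, valuation $v$, and residue field of cardinality $q_F$. We write $GL_n$ for $GL_n(F)$ and $\epsilon$ for the row vector $(0,\dotsc,0,1)$ of any length. For $b\geq0$ let
\[
 K(b)=\{\kappa\in GL_n(\cO)\mid\epsilon\kappa\equiv\epsilon \bmod \varpi^b\}.
\]
To a representation $\pi$ of finite length we attach
\[
 \cM(\pi)=\bigoplus_{b\geq0}\pi^{K(b)},\qquad H(\pi)=\sum_{b\geq0}\dim\pi^{K(b)}\,u^b.
\]
If $\pi$ is irreducible and generic with conductor exponent $c(\pi)$, then by \cite{JPSS81,Jacquet,Reeder}
\begin{equation}
\label{hilbert}
 H(\pi)=u^{c(\pi)}(1-u)^{-n}.
\end{equation}
Whenever the lowest nonzero component of $\cM(\pi)$ is a line, we call a generator of it a {\it newvector}.

We embed $GL_{n-1}$ in the upper left corner of $GL_n$. For $0\leq j\leq n-1$, let $A_j$ be the element of its spherical Hecke algebra supported on the double coset of $\mathrm{diag}(\varpi^{-1}I_j,I_{n-1-j})$. We scale these so that
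\[
 A(y)=\sum_{j=0}^{n-1}(-y)^jA_j
\]
acts by $\prod_i(1-x_i^{-1}y)$ on a spherical vector with Satake parameters $x_1,\dotsc,x_{n-1}$. The Iwahori decomposition of $K(b+1)$ shows that $A_j$ maps $\pi^{K(b)}$ into $\pi^{K(b+1)}$. Thus $\cM(\pi)$ is a graded module over $\mathbb{C}[A_0,\dotsc,A_{n-1}]$, where every $A_j$ has degree one and $A_0$ acts by inclusion.

For $z=q_F^s$ we put $\pi[z]=\pi\otimes|\det|^s$. Let $\pi_i$ be a representation of $GL_{n_i}$ for $1\leq i\leq r$, let $Q$ be the standard parabolic subgroup of type $(n_1,\dotsc,n_r)$, and let
\[
 I(z)=\pi_1[z_1]\times\dotsm\times\pi_r[z_r]
\]
be the normalized induced representation. We restrict its functions to $GL_n(\cO)$, so that the graded space $\cM(I(z))$ does not depend on $z$. A vector $f$ fixed by $K(b)$ is determined by the function $\Phi(\epsilon\kappa^{-1})=f(\kappa)$ on primitive row vectors $x\in\cO^n$, and $\Phi(x)$ depends only on $x$ modulo $\varpi^b$. Up to a nonzero constant, we have
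\begin{equation}
\label{hecke}
 A_j\Phi(x)=\sum_V z_1^{j_1}\dotsm z_r^{j_r}\,\delta_Q^{1/2}(p_V)\,(\pi_1\otimes\dotsm\otimes\pi_r)(p_V)\,\Phi(xp_V).
\end{equation}
Here $V$ runs over the $j$-dimensional spaces of columns in $(\cO/\varpi)^n$ annihilated by $x$. The element $p_V\in Q$ satisfies $p_V\cO^n=\cO^n+\varpi^{-1}V$, and $j_i$ is the dimension of the $i$-th graded piece of $V$ for the flag of $Q$.

Let $\lambda_j(z)$ be the product of the first $j$ terms of the list in which $z_1$ occurs $n_1$ times, then $z_2$ occurs $n_2$ times, and so on. By \eqref{hecke}, the operator $\widetilde{A}_j=\lambda_j(z)^{-1}A_j$ is a polynomial in the ratios $z_{i+1}/z_i$. By the {\it origin} we mean the point at which all these ratios vanish.

\begin{lemma}
\label{mackey}
We have $H(I(z))=\prod_iH(\pi_i)$. If every $\cM(\pi_i)$ is cyclic, then $\cM(I(z))$ is cyclic under the values of the $\widetilde{A}_j$ at the origin.
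\end{lemma}

\begin{proof}
We write $I(z)=\pi_1[z_1]\times I'$ and $x=(x_1,x_2)$ accordingly. The integral points of the corresponding maximal parabolic subgroup act transitively on the primitive vectors with $v(x_1)=e$. We filter $\cM(I(z))$ by the condition that $\Phi$ be supported on $v(x_1)\geq e$. The stabilizer of $(\varpi^e\epsilon,\epsilon)$ modulo $\varpi^b$ projects onto $K(b-e)\times K(e)$. Hence evaluation at this vector identifies the $e$-th graded piece of $I(z)^{K(b)}$ with
\[
 \pi_1^{K(b-e)}\otimes I'^{K(e)},\qquad 0\leq e\leq b.
\]
This proves the first assertion.

At the origin, only those $V$ which lie in the first block remain in \eqref{hecke} when $j<n_1$. Suppose that $\Phi$ is supported on $v(x_1)\geq e$. Then so is $\widetilde{A}_j\Phi$, and its value at $(\varpi^e\epsilon,\epsilon)$ involves only the $V$ annihilated by $\epsilon$, because the others lower $v(x_1)$. Therefore $\widetilde{A}_j$ induces a nonzero multiple of $A_j\otimes1$ on the associated graded space. When $j\geq n_1$, only those $V$ which contain the first block remain. Then $\widetilde{A}_j$ raises $e$ by one and induces a nonzero multiple of $1\otimes\widetilde{A}_{j-n_1}$. By induction on $r$ the associated graded module is cyclic, and hence so is the module itself.
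\end{proof}

The proof shows that the newvector of $I(z)$ takes its values in the span of the $Q(\cO)$-translates of the tensor product of newvectors. Suppose that an intertwining operator acts on the newvector of one factor by a scalar. Then the operator induced from it acts on the newvector by the same scalar. We shall use this freely.

\begin{proposition}
\label{standard}
Let $S$ be a standard module, that is, a product of essentially square integrable representations in Langlands order. Then $\cM(S)$ is free of rank one, and the Whittaker function of the newvector does not vanish at $1$. Here the additive character has conductor $\cO$.
\end{proposition}

\begin{proof}
For irreducible $S$ this is in \cite{JPSS81,Reeder}, and the same argument applies. Let $c$ be the sum of the conductor exponents of the factors. By \cite{JS}, a vector of $S$ is determined by the restriction of its Whittaker function $W$ to $GL_{n-1}$. For a vector in $S^{K(b)}$, we integrate this restriction against the spherical Whittaker function of $GL_{n-1}$ with parameters $y_1,\dotsc,y_{n-1}$, and divide by the $L$-factor. The result is a symmetric polynomial with constant term $W(1)$, and it determines the vector. By the functional equation \cite{JPSS83}, its degree in each variable is at most $b-c$. Lemma \ref{mackey} and \eqref{hilbert} show that all such polynomials occur. Finally, $A_j$ acts as a nonzero multiple of the $j$-th elementary symmetric polynomial.
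\end{proof}

We write $\St_m(\sigma)$ for the generalized Steinberg representation of length $m$ attached to a supercuspidal representation $\sigma$, and $\Sp(\Delta,d)$ for the Speh representation attached to a discrete series representation $\Delta$.

\begin{lemma}
\label{speh}
If $d\geq2$ and $\Delta$ is not an unramified character, then $\cM(\Sp(\Delta,d))=0$.
\end{lemma}

\begin{proof}
Let $\Delta=\St_m(\sigma)$. By Tadi\'c's determinantal formula \cite{Tadic,LM} and Lemma \ref{mackey},
\[
 H(\Sp(\Delta,d))=\det\bigl(H(\St_{m+i-j}(\sigma))\bigr)_{1\leq i,j\leq d}.
\]
By \eqref{hilbert}, the sequence $H(\St_l(\sigma))$ is geometric for $l\geq1$, and for $l\geq0$ if $\sigma$ is not an unramified character. So the last two rows are proportional.
\end{proof}

\subsection{Derivatives and deformations}

We call a representation {\it basic} if it is a unitary discrete series representation or a unitary unramified character of some $GL_d$. We set $\ell=d$ in the first case and $\ell=1$ in the second, and extend $\ell$ additively to products. In this subsection each $\pi_i$ is a product of basic representations. We put $\ell_i=\ell(\pi_i)$ and $\ell=\sum\ell_i$. Then $H(I(z))=u^c(1-u)^{-\ell}$ for some $c$.

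Each factor of $I(z)$ which is an unramified character of $GL_d$ has a cuspidal support of the form $\{\chi,\chi|\cdot|,\dotsc,\chi|\cdot|^{d-1}\}$. We attach to it the $d-1$ numbers $\alpha=\chi(\varpi)^{-1}q_F^{m+1/2}$ with $0\leq m\leq d-2$. Altogether we get $n-\ell$ numbers, each a constant multiple of some $z_i$. We define operators $A'_j$ by division of power series in $y$:
\begin{equation}
\label{division}
 A(y)=\prod_\alpha(1-\alpha y)\sum_{j\geq0}(-y)^jA'_j.
\end{equation}
Their coefficients in terms of the $A_j$ depend only on the multiset of twisted basic factors. Let $\omega_j(z)$ be the product of the first $j$ terms of the list in which $z_1$ occurs $\ell_1$ times, then $z_2$ occurs $\ell_2$ times, and so on.

\begin{theorem}
\label{frame}
The operators $\widetilde{A}'_j=\omega_j(z)^{-1}A'_j$, $0\leq j<\ell$, are polynomials in the ratios $z_{i+1}/z_i$. At every point of the closed polydisc $|z_{i+1}/z_i|\leq1$, the monomials in these operators, applied to the newvector, form a basis of $\cM(I(z))$.
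\end{theorem}

\begin{proof}
We may suppose that every $\pi_i$ is basic, since the general case follows by specializing some ratios to $1$.

We first show that $A'_j=0$ for $j\geq\ell$. It is enough to take $z$ in general position, so that $I(z)$ is irreducible and the $\alpha$ are distinct. Then $I(z)$ is a quotient of a standard module, and $\cM(I(z))$ is cyclic by Proposition \ref{standard}. Its Hilbert series shows that the operators generate a polynomial ring in $\ell$ variables.

The Bernstein-Zelevinsky filtration \cite[\S 3]{BZ} of the restriction of $I(z)$ to $GL_{n-1}$ has successive quotients
\[
 |\det|^{1/2}I(z)^{(m)}\times\Gamma_{m-1},\qquad 1\leq m\leq n,
\]
where $\Gamma_{m-1}$ is the compactly induced Gelfand-Graev representation of $GL_{m-1}$. A nonzero derivative of a character retains all of its segment except possibly the last member \cite{Zelevinsky}. By the Leibniz rule, $\alpha^{-1}$ is therefore a Satake parameter of every spherical constituent of $|\det|^{1/2}I(z)^{(m)}$. It follows that $A(\alpha^{-1})$ is nilpotent on the vectors fixed by $GL_{n-1}(\cO)$. As it lies in a polynomial ring, it vanishes on $\cM(I(z))$. Hence the division in \eqref{division} is exact.

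Next we examine the origin. By \eqref{division}, each $\widetilde{A}_j$ is a linear combination of $\widetilde{A}'_0,\dotsc,\widetilde{A}'_{\ell-1}$ whose coefficients are polynomials in the ratios. For $\ell_1+\dotsb+\ell_{i-1}\leq m<\ell_1+\dotsb+\ell_i$, put $j(m)=m+\sum_{i'<i}(n_{i'}-\ell_{i'})$. In the expression for $\widetilde{A}_{j(m)}$, the coefficient of $\widetilde{A}'_{m'}$ vanishes at the origin if $m'>m$, and it does not vanish there if $m'=m$. We can solve this system near the origin. Thus the Laurent polynomials $\widetilde{A}'_m$ are regular there, and so they are polynomials. By Lemma \ref{mackey} and the Hilbert series, their monomials give a basis at the origin.

In a fixed degree, let $\mathcal{D}$ be the determinant of the proposed basis. It is a polynomial in the ratios and does not vanish at the origin. By Proposition \ref{standard}, it does not vanish at any $z$ for which $I(z)$ is a quotient of a standard module. In particular, its zeros on the torus are points of reducibility. So its irreducible factors have the form $z_j/z_i-\gamma$ with $i<j$ and $\gamma\neq0$.

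It remains to exclude $|\gamma|\leq1$. At a general point of such a hypersurface, only the factors $\pi_i[z_i]$ and $\pi_j[z_j]$ can lie on a common cuspidal line. It suffices to show that $\pi_i[z_i]\times\pi_j[z_j]$ is a quotient of a standard module. This is clear if it is irreducible or if both factors are discrete series representations. A reducible product of a character and a discrete series representation has juxtaposed segments \cite{BaLaMi}, and the higher one comes first because $|\gamma|\leq1$. The claim follows, since a character is a quotient of the product of its cuspidal support in decreasing order.

Finally, a reducible product of two characters has linked segments $[a,b]$ and $[a',b']$ with $a'<a\leq b'+1\leq b$. It is a quotient of the product of the characters with segments $[b'+1,b]$, $[a,b']$, and $[a',b']$. The product of the last two is irreducible, and all its exponents are at most $b'$. So the claim holds in this case as well.
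\end{proof}

\subsection{Jacquet integrals of newvectors}

We now take $r=2$ and put $x=z_2/z_1=q_F^{-s}$.

\begin{proposition}
\label{order}
Let $\pi_1$ and $\pi_2$ be irreducible and tempered. Let $\Omega(x)$ be the value at $1$ of the Jacquet integral of the newvector of $I(z)$, for an additive character of conductor $\cO$. Then $x^{-n_1c(\pi_2)}\Omega(x)$ is a polynomial without zeros in $|x|\leq1$.
\end{proposition}

\begin{proof}
The Jacquet integral is a Laurent polynomial in $x$, and it defines a nonzero Whittaker functional for every $x\neq0$ \cite{CS}. By Proposition \ref{standard}, $\Omega(x)\neq0$ for $0<|x|\leq1$. We must find the order at $x=0$.

Let $c_i=c(\pi_i)$, and let $W_i$ be the Whittaker function of the newvector $f_i$ of $\pi_i$, with $W_i(1)=1$. By the proof of Lemma \ref{mackey}, the newvector $\Phi$ has the value $f_1\otimes f_2$ at $(\varpi^e\epsilon,\epsilon)$ if $e=c_2$, or if $e>c_2$ and $c_1=0$. Otherwise its value there is zero.

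The integral runs over the matrices
\[
 y=\begin{pmatrix}&I_{n_1}\\I_{n_2}&\end{pmatrix}\begin{pmatrix}I_{n_2}&Y\\&I_{n_1}\end{pmatrix},
\]
and these satisfy $\epsilon y^{-1}=(\epsilon,0)$. We choose an Iwasawa decomposition $y=p\kappa$ with $\epsilon\kappa^{-1}=(\varpi^e\epsilon,\epsilon)$. If $m_1$ and $m_2$ are the diagonal blocks of $p$, then $\epsilon m_1=\varpi^e\epsilon$. Thus $m_1=\varpi^em$ with $m$ in the mirabolic subgroup. Where it is nonzero, the integrand is
\[
 x^{n_1e+v(\det m)}\,W_1(\varpi^em)
\]
times a function independent of $x$ and $\pi_1$.

Now $W_1(m)\neq0$ implies $v(\det m)\geq0$. Equality can hold only if $m$ is the product of an upper unipotent matrix and an integral point of the mirabolic subgroup, and then $W_1(m)$ does not depend on $\pi_1$. Hence $\Omega(x)$ has order at least $n_1c_2$. Up to a value of the central character of $\pi_1$, the coefficient of $x^{n_1c_2}$ depends only on $n_1$ and $\pi_2$.

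To see that this coefficient is nonzero, we take $\pi_1$ to be a product of ramified unitary characters. Then $L(s,\pi_1)=1$, so $W_1(m)=0$ when $v(\det m)>0$. In this case $\Omega(x)$ consists of that single term, and we know that $\Omega\neq0$.
\end{proof}

\begin{lemma}
\label{GK}
Suppose in addition that $\pi_1$ is unramified. Then the standard intertwining operator acts on newvectors by a monomial in $x$ times $L(s,\pi_1\times\widetilde{\pi}_2)/L(1+s,\pi_1\times\widetilde{\pi}_2)$.
\end{lemma}

\begin{proof}
By multiplicativity we may assume that $\pi_1$ is a character of $GL_1$ and that $\pi_2$ is a discrete series representation. The normalized operator is holomorphic and nonzero for $\mathrm{Re}(s)\geq0$, and its inverse is the normalized operator in the opposite direction \cite[\S I]{MW}. In this half plane it has a kernel only if $\pi_2=\St_m(\chi)$ with $\chi$ unramified. The kernel is then an unramified twist of $\St_{m+1}(\chi)$. It has conductor exponent $m$, so it does not contain the newvector, whose level is $m-1$. The same holds in the opposite direction. Thus the normalized scalar has no zero or pole in $\mathbb{C}^\times$, and it is a monomial.
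\end{proof}

\section{The Spectral Expansion}
\label{sec:spectral}

\subsection{Winding numbers for discrete representations}

For an effective divisor $\n$, let $K(\n)$ be the product of the local groups $K(b)$ given by its multiplicities. For $z=q^s$ we again write $\pi[z]=\pi\otimes|\det|^s$. At a place $v$ this is the twist by $z^{\deg v}$. In each class of cuspidal representations modulo such twists, we choose a representative $\rho$ whose central character is trivial on $\mathbf{a}$. The numbers $\xi$ with $\rho[\xi]\simeq\rho$ form a cyclic group, whose order $f(\rho)$ divides the rank of $\rho$.

By \cite{MW}, every discrete automorphic representation is a twist of a unique $\Sp(\rho,d)$. By \cite{Laf02}, the local components of $\rho$ are tempered, and the zeros of $L(s,\rho_1\times\widetilde{\rho}_2)$ lie on $\mathrm{Re}(s)=1/2$. Lemma \ref{speh} shows that $\Sp(\rho,d)$ has a vector fixed by some $K(\n)$ only if $d=1$ or $\rho$ is everywhere unramified. From now on a {\it discrete representation} means one of these. Its local components are products of basic representations, and at every place $\ell$ is the rank of $\rho$.

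\begin{lemma}
\label{twist}
If $\xi^{f(\rho)}=1$, then multiplication by $\xi^{\deg\det}$ fixes the newform of $\Sp(\rho,d)$.
\end{lemma}

\begin{proof}
By multiplicity one the newform is an eigenvector. Let $m$ be the rank of $\rho$. If $d=1$, the Whittaker function of the newform is nonzero at a diagonal matrix of degree $\pm m(m-1)(g-1)$, which is divisible by $f(\rho)$. So the eigenvalue is $1$. If $d>1$, we apply this to the constant term along the parabolic subgroup of type $(m,\dotsc,m)$.
\end{proof}

The {\it type} of a family of discrete representations $\pi_i=\Sp(\rho_i,d_i)$ consists of the ranks of the $\rho_i$, the integers $d_i$ and $f_i=f(\rho_i)$, and the list of equalities among the $\rho_i$. We put $D_i=\deg\n(\rho_i)$.

The global intertwining operator from $\pi_1[z_1]\times\pi_2[z_2]$ to $\pi_2[z_2]\times\pi_1[z_1]$ acts on newvectors by a rational function $m_{12}(x)$ of $x=z_2/z_1=q^{-s}$. By unitarity it has no zero or pole on the unit circle. Since $m_{12}(x)m_{21}(x^{-1})=1$, there is a unique factorization
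\begin{equation}
\label{WH}
 m_{12}(x)=\gamma_{12}\,x^{\kappa_{12}}\,\frac{b_{12}(x)}{b_{21}(x^{-1})},
\end{equation}
where $\gamma_{12}$ is a constant, $\kappa_{12}\in\mathbb{Z}$, and the rational functions $b_{ij}$ have no zero or pole in $|x|\leq1$ and satisfy $b_{ij}(0)=1$. By Lemma \ref{twist} and uniqueness, $b_{12}$ is invariant under multiplication of $x$ by roots of unity of order dividing $f_1$ or $f_2$.

\begin{proposition}[Cuspidal cases]
\label{cuspidal}
Let $\pi_1$ and $\pi_2$ be cuspidal of ranks $n_1$ and $n_2$. Then $\kappa_{12}-n_1D_2-n_2D_1$ depends only on the type and $g$. If $\pi_1=\pi_2$, then $\gamma_{12}=-1$.
\end{proposition}

\begin{proof}
We form the Eisenstein series of the newvector. We evaluate its Whittaker function at the diagonal matrix which gives every local additive character conductor $\cO_v$. By \cite{CS}, the result is a nonzero constant times
\[
 \frac{\prod_{v\in S}\Omega_v(x^{\deg v})}{L^S(1+s,\pi_1\times\widetilde{\pi}_2)}
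\]
times a monomial in $z$ whose exponents depend only on $n_1$, $n_2$, and $g$. Here $S$ is the set of ramified places. The denominator has no zero in $|x|\leq1$. It has no pole there either, except for simple poles at $x^{f_1}=1$ when $\pi_1=\pi_2$.

By the functional equation of Eisenstein series, $m_{12}(x)$ is the quotient of this Whittaker value by the one for the opposite order. The first assertion now follows from Proposition \ref{order} and the identity $(1-x^{f_1})/(1-x^{-f_1})=-x^{f_1}$. If $\pi_1=\pi_2$, the same identity gives $\gamma_{12}=m_{12}(1)=-1$.
\end{proof}

\begin{proposition}[Residual cases]
\label{residual}
For any discrete representations $\pi_1$ and $\pi_2$, the integer $\kappa_{12}$ is an affine function of $(D_1,D_2)$, with integer coefficients depending only on the type and $g$. If $\pi_1=\pi_2$, then $\gamma_{12}=-1$.
\end{proposition}

\begin{proof}
By symmetry we may assume that $d_1>1$, so that $\rho_1$ is unramified. Put $L(s)=L(s,\rho_1\times\widetilde{\rho}_2)$. The poles of $L$ are determined by the type. The number of its zeros, as a function of $x$, is $\mathrm{rank}(\rho_1)D_2$ plus a number determined by the type and $g$. By Lemma \ref{GK}, the scalar for $(\rho_1,\rho_2)$ is a constant times $x^eL(s)/L(1+s)$. Proposition \ref{cuspidal} shows that $e$ is an affine function of the required kind.

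We embed $\pi_i$ in a product of $d_i$ twists of $\rho_i$. Then $m_{12}$ is a product of $d_1d_2$ translates of this scalar, by amounts depending only on $d_1$ and $d_2$. The integer $\kappa_{12}$ is the number of its zeros minus the number of its poles in $|x|<1$. Since all zeros of $L$ lie on $\mathrm{Re}(s)=1/2$, the first assertion follows.

If $\pi_1=\pi_2$, the Gindikin-Karpelevich formula shows that $m_{12}$ is a positive constant times
\[
 \prod_{i=1}^{d_1}\frac{L(s+1-i)}{L(s+i)}.
\]
The root number of $L$ is $1$. So the factors with $i>1$ are positive at $s=0$, and the factor with $i=1$ has a negative limit. Hence $m_{12}(1)=-1$.
\end{proof}

\subsection{The truncated trace}

Let $\cE$ be a vector bundle of rank $n$ on $X$. We list its Harder-Narasimhan slopes with multiplicities as $\mu_1\geq\dotsb\geq\mu_n$. Its {\it polygon} is the function
\[
 j\longmapsto\mu_1+\dotsb+\mu_j-\frac{j}{n}\deg\cE,\qquad 0\leq j\leq n.
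\]
Let $T$ be a real function on $\{0,\dotsc,n\}$ with $T(0)=T(n)=0$. We say that $T$ is {\it sufficiently regular} if all the numbers $2T(j)-T(j-1)-T(j+1)$ are sufficiently large. Let $J^T(\n)$ be the number of isomorphism classes of pairs $(\cE,\phi)$, where $0\leq\deg\cE<n$, the polygon of $\cE$ is at most $T$, and $\phi:\cE\to\cO_\n$ is a surjection. This is the number of points in the truncation of $GL_n(k)\mathbf{a}^{\mathbb{Z}}\backslash GL_n(\mathbb{A})/K(\n)$.

For $T$ sufficiently regular in terms of $\n$, the number $J^T(\n)$ is Arthur's truncated trace of the idempotent of $K(\n)$. Indeed, over a function field the kernel on the diagonal is exactly equal to the parabolic kernel attached to a sufficiently large gap between slopes, so the alternating sum of kernels vanishes outside the truncated region (cf. \cite[Chapter V]{Laf97}).

To state the spectral expansion, let $M=GL_{n_1}\times\dotsm\times GL_{n_r}$ and let $\pi=\pi_1\otimes\dotsm\otimes\pi_r$ with $\pi_i$ discrete. We put
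\[
 X_M=\Bigl\{z\in\mathbb{C}^r\ \Big|\ |z_i|=1,\ \prod z_i^{n_i}=1\Bigr\}.
\]
A parabolic subgroup $Q$ with Levi factor $M$ is an ordering of the blocks. We denote by $I_Q(z)$ the space of $K(\n)$-fixed vectors in the corresponding induced representation, realized on a space independent of $z$. Let $M_{Q|P}(z):I_P(z)\to I_Q(z)$ be the standard intertwining operator.

The {\it stabilizer} of $\pi$ is generated by the permutations of equal factors and by the twists $\pi_i\simeq\pi_i[\xi_i]$ with $\xi_i^{f_i}=1$. It acts on $X_M$. An element $\sigma$ with underlying permutation $w$ gives an operator $U_\sigma(z):I_P(z)\to I_P(\sigma z)$, namely the standard operator for $w$ followed by the twist. Let $L$ be the Levi subgroup obtained by merging the blocks in each cycle of $w$, and let $X_L\subset X_M$ consist of the $z$ which are constant on cycles. We choose $P$ so that the blocks of each cycle are consecutive. We write $\mathcal{P}(L)$ for the set of orderings obtained from $P$ by permuting the cycles.

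The following is the spectral expansion of \cite[\S VI.2]{Laf97} and \cite[Chapter I]{Laf02}; see also \cite[\S 5]{Yu}. We omit the values of the constants, as we shall not use them.

\begin{theorem}[L. Lafforgue]
\label{trace}
For $T$ sufficiently regular in terms of $\n$, the number $J^T(\n)$ is the dimension of the space of $K(\n)$-fixed vectors in the discrete spectrum of $GL_n(k)\mathbf{a}^{\mathbb{Z}}\backslash GL_n(\mathbb{A})$, plus a linear combination of the integrals
\begin{equation}
\label{term}
 \int_{z_0X_L}\ \lim_{\mu\to1}\ \tr\Bigl(\sum_{Q\in\mathcal{P}(L)}\Theta_Q^T(\xi\mu)\,M_{Q|P}(z)^{-1}M_{Q|P}(z\xi\mu)\,U_\sigma(z)\Bigr)\,dz.
\end{equation}
Here $\mu\in X_L$, and $dz$ is the invariant probability measure. The indices and the functions $\Theta_Q^T$ are as follows.
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item The pair $(M,\pi)$ runs over the data with $M\neq GL_n$, up to order, and $\sigma$ runs over the stabilizer of $\pi$.
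\item The pair $(z_0,\xi)$ runs over a finite set of torsion points of $X_M\times X_L$ with $\sigma z_0=\xi z_0$. This set and the coefficients of the linear combination depend only on the type of $\pi$ and on $\sigma$.
\item The function $\Theta_Q^T$ is the Fourier transform of a cone and depends only on $L$, $Q$, and $T$. It is rational, with at most simple poles along the walls $\mu_i=\mu_j$ of neighbouring cycles. The operator-valued sum in \eqref{term} is regular at $\mu=1$.
\end{enumerate}
\end{theorem}

\subsection{The contribution of Eisenstein series}

We keep this notation and put $\ell=\sum_i\mathrm{rank}(\rho_i)$. Let $\omega_{Q,j}$ be the monomial $\omega_j$ formed with the ordering $Q$. We define two further monomials by
\[
 \kappa_Q(z)=\prod_{i<_Pj,\ j<_Qi}(z_j/z_i)^{\kappa_{ij}},\qquad
 \kappa_w(z)=\prod_{i<_Pj,\ w(j)<_Pw(i)}(z_j/z_i)^{\kappa_{ij}}.
\]

\begin{theorem}
\label{evaluation}
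The sum over $\n$ of $u^{\deg\n}$ times the integral \eqref{term} is
\begin{equation}
\label{value}
 \mathrm{sgn}(w)\,\kappa_w(z_0)\,u^{D_1+\dotsb+D_r}\lim_{\mu\to1}\sum_{Q\in\mathcal{P}(L)}\Theta_Q^T(\xi\mu)\,\kappa_Q(\xi\mu)\prod_{j=0}^{\ell-1}\zeta\bigl(\omega_{Q,j}(\xi\mu)u\bigr).
\end{equation}
\end{theorem}

\begin{proof}
Fix $\n$. Consider the tuples $\mathfrak{j}=(\mathfrak{j}_0,\dotsc,\mathfrak{j}_{\ell-1})$ of effective divisors with sum $\n-\sum_i\n(\rho_i)$. To $\mathfrak{j}$ we attach the vector of $I_Q(z)$ obtained from the newvector by applying $\prod_{v,j}(A'_{v,j})^{v(\mathfrak{j}_j)}$. Let $B_Q(z)$ be the matrix with these vectors as columns. By Theorem \ref{frame},
\[
 B_Q(z)=\widetilde{B}_Q(z)Y_Q(z),\qquad Y_Q(z)=\mathrm{diag}\Bigl(\prod_j\omega_{Q,j}(z)^{\deg\mathfrak{j}_j}\Bigr),
\]
where $\widetilde{B}_Q$ is a polynomial in the consecutive ratios for $Q$ and is invertible on the closed polydisc. The function $b_Q(z)=\prod_{i<_Qj}b_{ij}(z_j/z_i)$ is also holomorphic and invertible there.

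Intertwining operators commute with the $A'_{v,j}$. Decomposing them into operators for pairs of blocks, we obtain from \eqref{WH}, Proposition \ref{residual}, and Lemma \ref{twist}
\begin{align*}
 M_{Q|P}(z)B_P(z)&=\gamma_Q\,\kappa_Q(z)\,\frac{b_P(z)}{b_Q(z)}\,B_Q(z),\\
 U_\sigma(z)B_P(z)&=\mathrm{sgn}(w)\,\kappa_w(z)\,\frac{b_P(z)}{b_P(\sigma z)}\,B_P(\sigma z),
\end{align*}
where $\gamma_Q$ is a constant. For $z\in z_0X_L$ we have $\sigma z=z\xi$ and $\kappa_w(z)=\kappa_w(z_0)$. Put $G_Q=b_Q^{-1}B_Q$. In the basis $B_P(z)$, the operator in \eqref{term} has the matrix
\[
 \mathrm{sgn}(w)\kappa_w(z_0)\Bigl(\sum_Q\Theta_Q^T(\xi\mu)\kappa_Q(\xi\mu)\,G_Q(z)^{-1}G_Q(z\xi\mu)\Bigr)\,G_P(z\xi\mu)^{-1}G_P(z\xi).
\]
The product of the last two matrices is the identity at $\mu=1$. Since the whole expression is regular there, this product can be deleted. We may then integrate over $z$ for generic $\mu$ before passing to the limit.

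For each $Q$, we have
\[
 \tr\bigl(G_Q(z)^{-1}G_Q(z\xi\mu)\bigr)=\frac{b_Q(z)}{b_Q(z\xi\mu)}\tr\bigl(\widetilde{B}_Q(z)^{-1}\widetilde{B}_Q(z\xi\mu)\,Y_Q(\xi\mu)\bigr).
\]
On $z_0X_L$ this depends only on the ratios between consecutive cycles of $Q$. These ratios are equidistributed on a product of unit circles, and the function is holomorphic on the corresponding closed polydisc. Its mean is therefore its value at the centre. There only the ratios within cycles remain, and these are not changed by $\xi\mu\in X_L$. Hence the mean is $\tr Y_Q(\xi\mu)$. Summing over all $\n$ and $\mathfrak{j}$ gives \eqref{value}.
\end{proof}

We now eliminate $T$. We identify two functions of $T$ if they agree for all sufficiently regular $T$. On the resulting vector space we fix a linear form $\Lambda$ with $\Lambda(1)=1$. This choice depends only on $n$. We put
\[
 J_n(u)=\sum_\n\Lambda\bigl(J^T(\n)\bigr)u^{\deg\n},\qquad
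 Z_{m,f}(u)=\sum_{\mathrm{rank}(\rho)=m,\ f(\rho)=f}u^{\deg\n(\rho)}.
\]
The class of a representative $\rho$ of rank $n$ has $n/f(\rho)$ members with central character trivial on $\mathbf{a}$. Thus
\begin{equation}
\label{classes}
 Z_n(u)=\sum_{f\mid n}\frac{n}{f}Z_{n,f}(u).
\end{equation}

We say that a power series attached to each function field is {\it of class $m$} if it is a rational function, has no pole in $|u|<q^{-m}$, and depends on the field only through $\zeta$. Such series form a ring.

\begin{corollary}
\label{spectral}
Suppose that $Z_{m,f}$ is of class $m+1$ for all $m<n$ and all $f$. Then $J_n(u)-\zeta(u)^nZ_n(u)$ is of class $n$.
\end{corollary}

\begin{proof}
By \eqref{hilbert}, the cuspidal spectrum contributes $\zeta(u)^nZ_n(u)$. The residual spectrum contributes a linear combination of the series $Z_{m,f}(0)\zeta(u)^m$ with $m<n$.

There are only finitely many types. We fix a type together with $\sigma$, $z_0$, $\xi$, and $Q$, and we sum the corresponding part of \eqref{value} over $\pi$. By Proposition \ref{residual}, it depends on $\pi$ only through a product
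\[
 \prod_\rho\bigl(\chi_\rho(\mu)u^{e_\rho}\bigr)^{\deg\n(\rho)}
\]
over the distinct $\rho_i$. Here $e_\rho\geq1$, and $\chi_\rho(\mu)$ is a root of unity times a monomial in $\mu$. Both are determined by the fixed data and $g$. The representations $\rho$ range over those with given rank and given $f(\rho)$, subject to two conditions: they are distinct, and those which occur in a residual factor are unramified.

By inclusion and exclusion, the sum is a polynomial in constants $Z_{m,f}(0)$ and in series $Z_{m,f}(\chi(\mu)u^e)$, with $m<n$, $e\geq1$, and $\chi$ as above. We compute the limit as the constant term of a Laurent expansion along a generic one-parameter subgroup of $X_L$. The poles of the $\Theta_Q^T$ have order less than $n$. So the limit is a finite sum of products of a function of $T$ with a series of class $n$. It remains to apply $\Lambda$.
\end{proof}

\section{Vector Bundles with Level Structure}

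\subsection{Harder-Narasimhan types}
\label{sec:clusters}

For a coherent sheaf $\cF$ on $X$, we define
\[
 w(\cF;u)=\sum_\n\#\Surj(\cF,\cO_\n)\,u^{\deg\n},\qquad
 W(\cF;u)=\sum_\n\#\bigl(\Surj(\cF,\cO_\n)/\Aut\cF\bigr)u^{\deg\n}.
\]
If $\cE$ is a bundle of rank $r$ and $\tau$ is a torsion sheaf, then sorting homomorphisms by their images gives
\begin{equation}
\label{small-w}
 w(\cE\oplus\tau;u)=w(\tau;q^ru)\,\frac{\zeta(q^ru)}{\zeta(u)}.
\end{equation}

\begin{lemma}
\label{gap}
We have $W(\tau\oplus\cE;u)=W(\tau;u)W(\cE;u)$. If every slope of a bundle $\cE_1$ exceeds every slope of a bundle $\cE_2$ by more than $2g+D$, then
\[
 W(\cE_1\oplus\cE_2;u)\equiv W(\cE_1;u)W(\cE_2;u) \bmod u^{D+1}.
\]
\end{lemma}

\begin{proof}
The automorphism group of the direct sum is $(\Aut\cE_1\times\Aut\cE_2)\ltimes\Hom(\cE_2,\cE_1)$. Let $\phi$ be a surjection onto $\cO_\n$ with $\deg\n\leq D$. The image of $\cE_1$ is a subsheaf isomorphic to some $\cO_{\n_1}$, with quotient $\cO_{\n-\n_1}$. Since $\Ext^1(\cE_2,\cE_1(-\n))=0$, the map $\Hom(\cE_2,\cE_1)\to\Hom(\cE_2,\cO_{\n_1})$ is onto. Hence the orbits of $\Hom(\cE_2,\cE_1)$ correspond to pairs of surjections $\cE_1\to\cO_{\n_1}$ and $\cE_2\to\cO_{\n-\n_1}$. With $\tau$ in place of $\cE_1$, the same argument works for every $\n$.
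\end{proof}

We write $\cF\geq0$ if all slopes of $\cF$ modulo torsion are nonnegative. We set
\[
 \mathcal{W}(y,t,u)=\sum_{\cE\geq0}W(\cE;u)\,y^{\mathrm{rank}\,\cE}t^{\deg\cE},
\]
where the sum is over isomorphism classes of vector bundles.

\begin{proposition}
\label{cluster}
There are series $c_{m,d}(u)\in\mathbb{Q}[[u]]$, depending on $d$ only modulo $m$, with the following properties.
\begin{enumerate}[label=$(\mathrm{\roman*})$]
\item Modulo any given power of $u$, the coefficient of $y^mt^d$ in $\log\mathcal{W}$ equals $c_{m,d}(u)$ for all large $d$.
\item The series $J_n(u)-\sum_{d=0}^{n-1}c_{n,d}(u)$ is a polynomial in the $c_{m,d}(u)$ with $m<n$, whose coefficients depend only on $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Harder-Narasimhan types form a commutative monoid under direct sum. Let $W_\alpha$ be the sum of $W(\cE;u)$ over the finitely many bundles of type $\alpha$. In the completed monoid algebra we write
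\begin{equation}
\label{exp}
 \sum_\alpha W_\alpha[\alpha]=\exp\Bigl(\sum_{\alpha\neq0}c_\alpha[\alpha]\Bigr).
\end{equation}
We work modulo $u^{D+1}$. Suppose that two consecutive slopes of $\alpha$ differ by more than $2g+D$. By Lemma \ref{gap}, the part of the left side indexed by the summands of $\alpha$ is a product of two series, one for each side of the gap. Its logarithm does not involve $[\alpha]$, so $c_\alpha=0$.

Let $c_{m,d}$ be the sum of the $c_\alpha$ of rank $m$ and degree $d$. By what we have shown, it converges $u$-adically. Tensoring with a line bundle of degree one proves the periodicity. When $d$ is large, all slopes of the contributing types are nonnegative. This gives (i).

Next let $\alpha=\alpha_1+\dotsb+\alpha_s$ have rank $n$, with every $c_{\alpha_i}\neq0$. The slopes of each $\alpha_i$ lie in an interval of length $n(2g+D)$. Let $\overline{\alpha}$ be obtained by replacing each $\alpha_i$ with the semistable type of the same rank and degree. The polygon of $\overline{\alpha}$ is at most that of $\alpha$.

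Suppose that the polygon of $\alpha$ exceeds $T$, and let $j$ be a point where the excess is greatest. Then
\[
 \mu_j-\mu_{j+1}\geq2T(j)-T(j-1)-T(j+1).
\]
If $T$ is sufficiently regular, no $\alpha_i$ has slopes on both sides of this gap, and so the two polygons agree at $j$. Thus the polygon of $\alpha$ is at most $T$ if and only if that of $\overline{\alpha}$ is.

Consequently, \eqref{exp} expresses $\sum_\n J^T(\n)u^{\deg\n}$ modulo $u^{D+1}$ as a polynomial in the $c_{m,d}$. Its coefficients are functions of $T$ which depend only on $n$. The terms with $s=1$ add up to $\sum_{d=0}^{n-1}c_{n,d}$. Applying $\Lambda$ gives (ii).
\end{proof}

\subsection{Nilpotent endomorphisms}
\label{sec:nilpotent}

Let $\theta$ be a nilpotent endomorphism of a coherent sheaf $\cF$, and put $\cF_i=\theta^i\cF/\theta^{i+1}\cF$. The ranks of the $\cF_i$ form a partition $\mathbf{r}=(r_0\geq r_1\geq\dotsb)$ of the rank of $\cF$. Summing over the pairs $(\cF,\theta)$ with $\cF\geq0$ and with this partition, we define
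\[
 \mathcal{N}_{\mathbf{r}}(t,u)=\sum_{(\cF,\theta)}\frac{w(\coker\theta;u)}{\#\Aut(\cF,\theta)}\,t^{\deg\cF},\qquad
 S_{\mathbf{r}}(t)=\frac{\mathcal{N}_{\mathbf{r}}(t,0)}{\mathcal{N}_{\emptyset}(t,0)}.
\]
The empty partition corresponds to torsion sheaves. The series $S_{\mathbf{r}}$ counts the pairs in which $\cF$ is a vector bundle. We use the following results of \cite{Schiffmann}; see also \cite{MS}.

\begin{theorem}[O. Schiffmann]
\label{schiffmann}
Each $S_{\mathbf{r}}(t)$ is a rational function. These functions, and the numbers of indecomposable bundles of given rank and degree, depend on $X$ only through $\zeta$.
\end{theorem}

The level structure changes this count by an explicit product.

\begin{proposition}
\label{product}
For every partition $\mathbf{r}$, we have
\[
 \mathcal{N}_{\mathbf{r}}(t,u)=\mathcal{N}_{\mathbf{r}}(t,0)\,\zeta(u)^{-1}\prod_{i\geq0}\zeta(q^{r_i}t^iu).
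\]
\end{proposition}

\begin{proof}
All objects below are counted with the inverse order of their automorphism groups. We write $\chi=\dim\Hom-\dim\Ext^1$.

We begin with torsion sheaves. Let $\tau$ be an extension of $\tau''$ by $\tau'$, and fix surjections of $\tau'$ and $\tau''$ onto a subsheaf $\cO_{\n_1}$ of $\cO_\n$ and onto its quotient. They come from a map $\tau\to\cO_\n$ for a proportion $\#\Ext^1(\tau'',\cO_{\n_1})^{-1}$ of the extension classes. In that case there are $\#\Hom(\tau'',\cO_{\n_1})$ such maps. Since $\chi$ vanishes on torsion sheaves, the average of $w(\tau;u)$ over all extensions is $w(\tau';u)w(\tau'';u)$. For the same reason, the surjections $\tau\to\cO_\n$ with a given kernel have the same weighted count as that kernel. Therefore, for sums over torsion sheaves $\tau$ with a filtration having successive quotients $\tau_1,\tau_2,\dotsc$, we have
\begin{equation}
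\label{torsion}
 \sum w(\tau;u)\prod_{i\geq1}x_i^{\deg\tau_i}=\prod_{i\geq1}\zeta(x_iu)\cdot\sum\prod_{i\geq1}x_i^{\deg\tau_i}.
\end{equation}

A pair $(\cF,\theta)$ determines a chain of surjections $\cF_0\to\cF_1\to\dotsb$, and $\cF\geq0$ if and only if $\cF_0\geq0$. The pairs over a given chain have total weight $q^{-\sum\chi(\cF_i,\cF_{i+1})}$ (cf. \cite{Schiffmann,MS}). Indeed, suppose that the restriction $\theta'$ of $\theta$ to $\theta\cF$ is given. Then $(\cF,\theta)$ amounts to a lift of $\cF_0\to\cF_1=\coker\theta'$ to the cone of $\theta'$. Lifts exist because $\Ext^2$ vanishes. Their total weight is $q^{-\chi(\cF_0,\ker\theta')}=q^{-\chi(\cF_0,\cF_1)}$, and the claim follows by induction.

Write $\cF_0=\cE\oplus\tau$ and $\cK_i=\ker(\cF_0\to\cF_i)$. The chain induces a filtration $\cK_i\cap\tau$ of $\tau$, with quotients $\tau_i$ for $i\geq1$, and a filtration $\overline{\cK}_i$ of $\cE$, where $\overline{\cK}_i$ has rank $r_0-r_i$. We fix $\cE$ with its filtration and sum over the remaining data. Each unit of $\deg\tau_i$ contributes the following four factors.
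\begin{enumerate}[label=$(\mathrm{\arabic*})$]
\item The factor $t^i$ comes from $\deg\cF=\sum_j\deg\cF_j$.
\item The factor $q^{r_{i-1}+r_i-r_0}$ comes from $q^{-\sum\chi(\cF_j,\cF_{j+1})}$, by the Riemann-Roch theorem.
\item The factor $q^{r_0-r_{i-1}}$ comes from the choices of $\cK_{i-1}$ inside $\cK_i$, which form a torsor under $\Hom(\overline{\cK}_{i-1},\tau_i)$.
\item The factor $q^{-r_0}$ comes from the subgroup $\Hom(\cE,\tau)$ of $\Aut\cF_0$.
\end{enumerate}
Their product is $x_i=t^iq^{r_i-r_0}$. The proposition now follows from \eqref{small-w} and from \eqref{torsion} with $q^{r_0}u$ in place of $u$.
\end{proof}

By the Siegel mass formula \cite{HN}, the sum of $(\#\Aut\cE)^{-1}$ over all bundles of rank $n$ and of any fixed degree is
\[
 \beta_n=\frac{h}{q-1}\,q^{(n^2-1)(g-1)}\prod_{i=2}^n\zeta(q^{-i}).
\]

\begin{corollary}
\label{geometric}
The series $J_n(u)-n\beta_n\zeta(q^nu)/\zeta(u)$ is of class $n$.
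\end{corollary}

\begin{proof}
By Proposition \ref{cluster}, it suffices to show that $c_{m,d}(u)-\beta_m\zeta(q^mu)/\zeta(u)$ is of class $m$ for all $m$ and $d$.

By Burnside's lemma, $W(\cF;u)$ is the average of $w(\coker(\gamma-1);u)$ over $\gamma\in\Aut\cF$. A pair $(\cF,\gamma)$ is canonically the direct sum of a part on which $\gamma-1$ is nilpotent and a part on which it is invertible. Hence the analogue of $\mathcal{W}$ for coherent sheaves is $\sum_{\mathbf{r}}y^{|\mathbf{r}|}\mathcal{N}_{\mathbf{r}}(t,u)$ times a series independent of $u$. By Lemma \ref{gap}, division by the coefficient of $y^0$ gives $\mathcal{W}$ itself. Proposition \ref{product} now yields
\[
 \log\mathcal{W}(y,t,u)-\log\mathcal{W}(y,t,0)=R(y,t,u)-R(y,t,0),
\]
where
\[
 R(y,t,u)=\log\sum_{\mathbf{r}}y^{|\mathbf{r}|}S_{\mathbf{r}}(t)\prod_{i\geq0}\frac{\zeta(q^{r_i}t^iu)}{\zeta(t^iu)}.
\]
Each of these products is finite. So the coefficient $R_m(t,u)$ of $y^m$ in $R$ is rational in $(t,u)$.

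The coefficient of each power of $u$ in $R_m(t,u)-R_m(t,0)$ is a rational function of $t$. Its Taylor coefficients are eventually periodic with period $m$, by Proposition \ref{cluster}. Therefore
\begin{equation}
\label{residue}
 c_{m,d}(u)=c_{m,d}(0)-\sum_{\eta^m=1}\Res_{t=\eta}\ t^{-d-1}\bigl(R_m(t,u)-R_m(t,0)\bigr).
\end{equation}
This is a rational function of $u$. By the Krull-Schmidt theorem, $c_{m,d}(0)$ is determined by the numbers of indecomposable bundles. Theorem \ref{schiffmann} then shows that $c_{m,d}(u)$ depends only on $\zeta$.

For $|t|=1$, the factors with $r_i<m$ have no pole in $|u|<q^{-m}$. The only other term of $R_m$ is $S_{(m)}(t)\zeta(q^mu)/\zeta(u)$, which comes from $\theta=0$. The Taylor coefficients of $S_{(m)}$ tend to $\beta_m$. So this term contributes $\beta_m\zeta(q^mu)/\zeta(u)$ to \eqref{residue}.
\end{proof}

\subsection{The rationality of the conductor zeta function}
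\label{sec:main}

\begin{theorem}
\label{main}
Let $k$ be a global function field and let $n\geq1$. The series $Z_n(u)$ and $Z_{n,f}(u)$ belong to $\mathbb{Q}(u)$, and they depend on $k$ only through $\zeta(u)$. Moreover, the difference
\begin{equation}
\label{difference}
 Z_n(u)-n\beta_n\frac{\zeta(q^nu)}{\zeta(u)^{n+1}}
\end{equation}
has no pole in $|u|<q^{-n}$.
\end{theorem}

\begin{proof}
We show by induction on $n$, for all function fields at once, that \eqref{difference} is of class $n$ and that every $Z_{n,f}$ is of class $n+1$. The first claim follows from Corollaries \ref{spectral} and \ref{geometric}, because $\zeta(u)^{-1}$ is of class $1$. For $n=1$ the hypothesis of Corollary \ref{spectral} is empty.

By the Langlands correspondence \cite{Laf02}, the classes counted by $Z_{n,f}$ correspond to the Frobenius orbits of length $f$ of irreducible local systems of rank $n/f$ on open subsets of $X_{\overline{\mathbb{F}}_q}$. The degree of the conductor of a class is $f$ times that of a member of its orbit. Let $k_e=k\mathbb{F}_{q^e}$. M\"obius inversion gives
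\[
 Z_{n,f}(k;u)=\frac1f\sum_{e\mid f}\mu(f/e)\,Z_{n/f,1}(k_e;u^f).
\]
Suppose that $f>1$. By induction the right side is rational, and it has no pole in $|u|<q^{-n/f-1}$. The zeta function of $k_e$ is determined by that of $k$. So $Z_{n,f}$ is of class $n+1$. By \eqref{classes}, the same is true of $Z_{n,1}$. Finally, all these series have integer coefficients, so they lie in $\mathbb{Q}(u)$.
\end{proof}

\begin{corollary}
\label{weyl}
The numbers $N_n(D)$ satisfy a linear recurrence with constant coefficients for all large $D$. There is a constant $A$ such that
\[
 N_n(D)=C_n\,q^{(n+1)D}+O(D^Aq^{nD}),\qquad
 C_n=\frac{n\,h^2\,q^{(n^2-2)(g-1)}}{(q-1)^2}\cdot\frac{\zeta(q^{-2})\dotsm\zeta(q^{-n})}{\zeta(q^{-n-1})^{n+1}}.
\]
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the only pole of $Z_n(u)$ in $|u|<q^{-n}$ is the simple pole of $\zeta(q^nu)$ at $u=q^{-n-1}$. The value of $C_n$ follows from $\lim_{u\to1/q}(1-qu)\zeta(u)=hq^{1-g}/(q-1)$.
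\end{proof}

\end{document}
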